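\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\ad}{asdim}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dist}{dist}
\newcommand{\an}{\ad_{AN}}
\newcommand{\Hl}{\{H_\lambda\}_{\lambda\in\Lambda}}
\newcommand{\G}{\widehat\Gamma}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Asymptotic dimension of relatively hyperbolic groups]
{Computing the asymptotic dimension of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated relatively hyperbolic group, $d$ the
largest asymptotic dimension of a peripheral subgroup, and $n$ the
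topological dimension of the Bowditch boundary. We prove that
$\ad G\le\max\{d,n+1\}$, with equality whenever $n\ne d$. For $n=d$
both values $d$ and $d+1$ occur. Under additional assumptions we
decide between them by showing that $\ad G=\max\{\cd G,d\}$.
\end{abstract}

\maketitle

\section{Introduction}

Following Gromov \cite{Gro}, one says that a metric space $S$ has
{\it asymptotic dimension} $\ad S\le m$ if, for every $r\ge 1$, it has
a uniformly bounded cover such that each subset of diameter at most
$r$ meets at most $m+1$ members. Requiring the members to have
diameter $O(r)$ defines the {\it asymptotic Assouad--Nagata dimension}
$\an S$. Largely because of its consequences for the Novikov
conjecture \cite{Yu}, finiteness of asymptotic dimension has been
established for many groups. The exact value is known much less often.
The model result is due to Buyalo and Lebedeva \cite{BL}: an infinite
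hyperbolic group satisfies $\ad G=\an G=\dim\partial G+1$.

This paper deals with the same problem for relatively hyperbolic
groups. Let $G$ be an infinite group with a finite symmetric
generating set $X$. Let $\Hl$ be a finite collection of infinite
subgroups, each generated by its intersection with $X$. The cosets
$P=gH_\lambda$ are called {\it peripheral}, and each has its own word
metric $\dist_P$. The {\it horoball} over $P$ is the graph with
vertices $(p,k)$, where $p\in P$ and the {\it depth} $k$ is a
nonnegative integer. The vertex $(p,k)$ is joined to $(p,k+1)$ and, if
$k\ge1$, to all $(q,k)$ with $0<\dist_P(p,q)\le 2^k$. The {\it cusped
space} $\X$ is obtained by attaching all horoballs to the Cayley graph
of $G$, identifying $(p,0)$ with $p$.

\begin{defn}[\cite{GM}]
The group $G$ is {\it hyperbolic relative to} $\Hl$ if $\X$ is a
hyperbolic metric space. Its Gromov boundary $\partial\X$ is then
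called the {\it Bowditch boundary}.
\end{defn}

This agrees with the definitions in \cite{Bow,F,RHG}, see \cite{Hr}.
Nothing is lost by excluding finite peripheral subgroups, as they can
be deleted from the collection. We set
$$
d=\max_\lambda\ad H_\lambda,\qquad d_{AN}=\max_\lambda\an H_\lambda,
\qquad n=\dim\partial\X,
$$
where $d=d_{AN}=0$ if $\Lambda$ is empty.

Osin \cite{Osin} proved that $\ad G<\infty$ whenever $d<\infty$.
Combined with the Hurewicz-type theorem \cite{BD2}, his argument
bounds $\ad G$ by $d$ plus a multiple of the cardinality of a certain
ball in $G$. Mackay and Sisto \cite{MS} showed that
$$
\max\{\ad G,d_{AN}\}\le\ad\X\le\max\{\ad G,d_{AN}+1\}.
$$
By a theorem of Buyalo \cite{Bu}, it follows that $\ad G$ is at most
one more than the capacity dimension of $\partial\X$. This is a metric
invariant, and it is infinite when $d_{AN}$ is. Finiteness of $\an G$
for $d_{AN}<\infty$ follows from \cite{MS} and the work of Hume
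\cite{Hu}, through an embedding of $G$ in a product. Our main result
replaces these estimates by a formula.

\begin{thm}\label{main}
Let $G$ be hyperbolic relative to $\Hl$, with $d<\infty$. Then
\begin{equation}\label{ineq}
\ad G\le\max\{d,\,n+1\}\le\max\{\ad G,\,d+1\}.
\end{equation}
Thus $\ad G=\max\{d,n+1\}$ if $n\ne d$, and $\ad G\in\{d,d+1\}$ if
$n=d$. Moreover, $\an G\le\max\{d_{AN},n+1\}$, and equality holds
except possibly when $n=d=d_{AN}$.
\end{thm}

No assumption on torsion or on finiteness properties of the peripheral
subgroups is made here. When $n=d\ge1$, both values occur (see Section
\ref{border}), so $n$ and $d$ do not determine $\ad G$. The missing
information is supplied by the cohomological dimension $\cd G$.

\begin{thm}\label{coh}
In the setting of Theorem \ref{main}, suppose that $G$ is torsion-free
and that every $H_\lambda$ has a finite classifying space. Then
$$
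\ad G=\max\{\cd G,\,d\},
$$
except possibly when $n=d=\cd G\ge2$ and
$H_d(H_\lambda;\ell^1(H_\lambda))\ne0$ for some $\lambda$.
\end{thm}

In the exceptional case some $H_\lambda$ carries a nonzero summable
cycle of top dimension. This is impossible if the $d$th
$\ell^2$-Betti number of $H_\lambda$ vanishes, for example if
$H_\lambda$ is amenable \cite{CG} or a Poincar\'e duality group; see
also \cite{Min} for combable groups. We do not know whether the
exceptional case ever occurs. We also leave open the choice between
$d$ and $d+1$ for groups with $n=d$ that do not virtually satisfy the
assumptions of Theorem \ref{coh}.

\begin{cor}\label{cor}
Let $G$ be torsion-free and hyperbolic relative to fundamental groups
of closed aspherical manifolds, and let $d<\infty$. Then $\ad G=\cd
G$. In particular, $\ad\pi_1(M)=\dim M-1$ for every noncompact
complete manifold $M$ of finite volume and pinched negative curvature.
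\end{cor}

The proof of Theorem \ref{coh} starts from a statement about arbitrary
groups.

\begin{thm}\label{gap}
If $G$ is finitely generated and $\ad G<\infty$, then $\ad G\le\cd
G+1$. If, in addition, $G$ is the fundamental group of a closed
aspherical manifold, then $\ad G=\cd G$.
\end{thm}

Dranishnikov \cite{Dr} raised the problem of proving $\ad G=\cd G$ for
torsion-free finitely presented groups of finite asymptotic dimension.
He showed that the dimension can be lowered when certain obstruction
cocycles have bounded integral primitives, and that the equality fails
for general metric spaces. We use his obstruction argument, and obtain
the primitives by rounding real ones. A gap similar to the one in
Theorem \ref{gap} was found by Yamauchi \cite{Yam} for graphs of large
girth.

The upper bound in Theorem \ref{main} adapts the self-similarity
argument of \cite{BL} to a substitute for the Gromov product, which
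measures the word distance from $1$ to a relative geodesic. The
peripheral cosets are then treated by means of an observation from
\cite{Osin}: their parts far from the points where geodesics from $1$
enter them are far from each other. The lower bound follows the
approach of \cite{BL} and \cite{MT} for hyperbolic spaces, but uses
covers of $\X$ that are not uniformly bounded.

Section 2 fixes notation and lists the known results that we need.
Sections 3 and 4 prepare the proof of Theorem \ref{main}, which is
given in Section 5. Theorem \ref{gap} is proved in Section 6, and
Theorem \ref{coh} and Corollary \ref{cor} in Section 7.

\section{Preliminaries}

\subsection{Notation and conventions}
We write $\dist$ for the word metric on $G$ associated to $X$, and
$|g|=\dist(1,g)$. Distances, diameters and neighborhoods in $G$ refer
to this metric unless we say otherwise. The distance in $\X$ from $1$
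to a vertex $x$ is denoted by $|x|_\X$, and $(x|y)$ is the Gromov
product in $\X$ based at $1$. The graph $\X$ is locally finite, so
$\dist$ and the metric of $\X$ are coarsely equivalent on $G$.
Except in Section 6, $G$ is hyperbolic relative to $\Hl$ and
$d<\infty$.

\subsection{Relatively hyperbolic groups}
Let $\G$ be the Cayley graph of $G$ with respect to
$X\sqcup\bigsqcup_\lambda(H_\lambda\setminus\{1\})$. Its geodesics are
called {\it relative geodesics}. For $P=gH_\lambda$, a {\it $P$-edge}
is an edge with endpoints in $P$ and label in
$H_\lambda\setminus\{1\}$. We denote by $I(x,y)$ the set of vertices
lying on relative geodesics from $x$ to $y$.

\begin{lem}\label{known}
There are integers $\nu,L\ge1$ with the following properties.
\begin{enumerate}
\item[(a)] In a geodesic triangle in $\G$, every vertex of one side is
within word distance $\nu$ of a vertex of one of the other sides.
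\item[(b)] Every $v\in I(x,y)$ is within $\nu$ of a vertex of each
word geodesic from $x$ to $y$. In particular,
$\dist(x,v)+\dist(v,y)\le\dist(x,y)+2\nu$.
\item[(c)] If a cycle of length $\ell$ in $\G$ contains exactly one
$P$-edge, then the endpoints of this edge are at word distance at most
$L\ell$.
\end{enumerate}
\end{lem}

These are \cite[Theorem 3.26]{RHG}, \cite[Proposition 8.13]{Hr} and
\cite[Lemma 2.27]{RHG}, respectively. The subgroups $H_\lambda$ are
undistorted in $G$ \cite[Lemma 4.15]{DS}. Hence $\ad G\ge d$ and
$\an G\ge d_{AN}$.

\subsection{Asymptotic dimension}
A {\it coloring} of a set is a map to an arbitrary set of colors; its
nonempty fibers are the {\it classes}. An {\it $(r,m)$-coloring} of a
metric space is one in which every subset of diameter at most $r$
receives at most $m+1$ colors. Thus $\ad S\le m$ if and only if $S$
has an $(r,m)$-coloring with uniformly bounded classes for every $r$.
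Equivalently, for every $r$ one can partition $S$ into uniformly
bounded sets and give each an index in $\{1,\dots,m+1\}$ so that
distinct sets of the same index are more than $r$ apart \cite{BD1}.

\begin{lem}\label{pu}
Suppose that $S$ has a $(2r,m)$-coloring, and choose a representative
in each class. There is a map $\mu$ from $S$ to probability measures
on $S$ such that $\mu(x)$ is supported on the representatives of the
classes at distance less than $r$ from $x$, and
$\|\mu(x)-\mu(y)\|_1\le4(m+1)\dist(x,y)/r$.
\end{lem}

\begin{proof}
Give the representative of $V$ the weight $\max\{0,1-\dist(x,V)/r\}$.
At most $m+1$ weights are nonzero and their sum is at least $1$.
Divide by the sum.
\end{proof}

\section{Relative geodesics and the word metric}

For $x,y\in G$ we define
$$
\beta(x,y)=\min\{|v| : v\in I(x,y)\}.
$$
Note that $\beta(x,y)\le\min\{|x|,|y|\}$ and $\beta(x,x)=|x|$. We will
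use part (a) of the next lemma without reference.

\begin{lem}\label{beta}
\begin{enumerate}
\item[(a)] $\beta(x_0,x_k)\ge\min_i\beta(x_{i-1},x_i)-(k-1)\nu$.
\item[(b)] $\beta(x,y)\ge|x|-\dist(x,y)-\nu$.
\item[(c)] If $g\in I(1,x)\cap I(1,y)$, then
$\beta(x,y)\ge|g|+\beta(g^{-1}x,g^{-1}y)-4\nu$.
\item[(d)] If $g\in I(1,x)$, $g'\in I(1,y)$ and $\beta(x,y)>|g|+\nu$,
then $\dist(g,g')\le\bigl||g|-|g'|\bigr|+6\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) follow from the corresponding parts of Lemma
\ref{known}. In (c), any $v\in I(x,y)$ is within $\nu$ of some $w\in
I(g,x)\cup I(g,y)$. Since $g\in I(1,w)$, we have
$$
|v|\ge|w|-\nu\ge|g|+\dist(g,w)-3\nu\ge|g|+\dist(g,v)-4\nu.
$$
In (d), $g$ is not within $\nu$ of $I(x,y)$, so it is within $\nu$ of
$I(1,y)$. Hence $g$ and $g'$ are within $2\nu$ and $\nu$,
respectively, of one word geodesic issuing from $1$. This gives the
estimate.
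\end{proof}

We say that $x$ {\it jumps over $[a,b]$ in $P$} if some relative
geodesic from $1$ to $x$ contains a $P$-edge going from $u$ to $v$,
with $|u|<a$ and $|v|>b$.

\begin{lem}\label{jump}
There is $\kappa\ge7\nu$ such that the following holds. If $x$ and $y$
jump over $[t-\kappa,t]$ in $P$ and $Q$, respectively, and
$\beta(x,y)\ge t$, then $P=Q$.
\end{lem}

\begin{proof}
Let $\kappa=L(16\nu+4)+7\nu$, and let $(u,v)$ and $(u',v')$ be the two
edges. By Lemma \ref{beta}(c), $\beta(v,x)$ and $\beta(v',y)$ exceed
$t-4\nu$. Thus $\beta(v,v')\ge t-6\nu>|u|+\nu$. Join $v$ to $v'$ by a
relative geodesic $q$. In the triangle formed by $q$ and the given
geodesics from $1$ to $v$ and $v'$, the vertex $u$ is not within $\nu$
of $q$. So it is within $\nu$ of $I(1,u')$, whence $|u|\le|u'|+2\nu$.
By symmetry and Lemma \ref{beta}(d), $\dist(u,u')\le8\nu$. Therefore
$q$ has length at most $8\nu+2$.

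Let $z$ be the last vertex of $q$ in $P$. Then
$\dist(u,z)\ge|z|-|u|>\kappa-6\nu$. Form a cycle from the $P$-edge
$(u,z)$, the part of $q$ from $z$ to $v'$, the $Q$-edge $(v',u')$, and
a word geodesic from $u'$ to $u$. Its length is at most $16\nu+4$. If
$P\ne Q$, it has only one $P$-edge, contrary to Lemma \ref{known}(c).
\end{proof}

In each peripheral coset $P$ we fix a point $e_P$ nearest to $1$ in
$\G$. The following lemma is a version of an argument in \cite[Section
3]{Osin}. It is needed only in Section \ref{border}.

\begin{lem}\label{far}
For every $R$ there is $R'$ such that the sets $P^\circ=\{x\in P:
\dist(x,e_P)>R'\}$ are pairwise more than $R$ apart.
\end{lem}

\begin{proof}
Suppose first that $x\in P\setminus\{e_P\}$ is at the same distance
from $1$ in $\G$ as $e_P$. Relative geodesics from $1$ to $e_P$ and
$x$ contain no $P$-edges. Together with the $P$-edge $(e_P,x)$ they
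form a triangle. If they have length at least $\nu+2$, consider the
vertex $\nu+2$ edges before $e_P$. By Lemma \ref{known}(a) it is
within $\nu$ of a vertex at most $2\nu+2$ edges before $x$. In all
cases $(e_P,x)$ is the only $P$-edge in a cycle of length at most
$4\nu+5$. So $\dist(x,e_P)\le L(4\nu+5)$.

Let $R'=L(4\nu+5)+2R+\kappa+3\nu$. Every $x\in P^\circ$ is then
reached by a relative geodesic from $1$ ending with the $P$-edge
$(e_P,x)$, and $|e_P|<|x|-R'+2\nu$. Let $y\in Q^\circ$ with
$\dist(x,y)\le R$, and put $t=|x|-R-\nu$. Then $\beta(x,y)\ge t$, and
$x$ and $y$ jump over $[t-\kappa,t]$ in $P$ and $Q$. Hence $P=Q$.
\end{proof}

We now compare $\beta$ with the Gromov product in $\X$.

\begin{lem}\label{cusp}
\begin{enumerate}
\item[(a)] There are $C,\e>0$ such that, if two vertices $x,y$ of $\X$
are adjacent or lie in one horoball, then
$$e^{-\e(x|y)}\le C\bigl(e^{-\e|x|_\X/2}+e^{-\e|y|_\X/2}\bigr).$$
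\item[(b)] For sequences in $G$, we have $\beta(x_i,y_i)\to\infty$ if
and only if $(x_i|y_i)\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be either $\beta$ or the Gromov product. Then
$\pi(x,z)\ge\min\{\pi(x,y),\pi(y,z)\}-{\rm const}$. The chain argument
used to construct visual metrics \cite[III.H.3.21]{BH} shows that, for
a sufficiently small $\e>0$,
\begin{equation}\label{chain}
e^{-\e\pi(x_0,x_k)}\le2\sum_{i=1}^ke^{-\e\pi(x_{i-1},x_i)}.
\end{equation}
For adjacent vertices $(x|y)\ge|x|_\X-1$. If $x$ and $y$ lie in one
horoball, increase the depth of both until they are adjacent or equal.
After $i$ steps from $x$, the distance from $1$ is at least
$\max\{i,|x|_\X-i\}$, and similarly for $y$. Applying (\ref{chain}) to
this path proves (a).

A geodesic in $\X$ or in $\G$ has at most $2t+1$ vertices $v$ with
$|v|_\X\le t$. Let $\Sigma(T)=\sum_{t\ge T}(2t+1)e^{-\e t/2}$, which
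tends to $0$ as $T\to\infty$. Given $T$, if $\beta(x,y)$ is large
enough, then $|v|_\X\ge T$ for all $v\in I(x,y)$. By (a) and
(\ref{chain}), $e^{-\e(x|y)}\le4C\Sigma(T)$. Conversely, let $(x|y)\ge
T$. Then $|v|_\X\ge T$ for all vertices $v$ of a geodesic from $x$ to
$y$ in $\X$. Consecutive vertices $u,v$ of depth $0$ on it are
adjacent in $\G$, so $\beta(u,v)=\min\{|u|,|v|\}\ge
\min\{|u|_\X,|v|_\X\}$. Thus $e^{-\e\beta(x,y)}\le4\Sigma(T)$.
\end{proof}

\section{Colorings obtained from the boundary}

In this section we assume $n<\infty$. A set $B\subseteq G$ is {\it
$t$-narrow} if $\beta(x,y)\ge t$ for all $x,y\in B$. A coloring of a
subset of $G$ has {\it type} $(a,b)$ if its classes are $a$-narrow and
every $b$-narrow subset receives at most $n+1$ colors.

\begin{lem}\label{top}
For every $a$ there is $b\ge a$ such that $\{x\in G:|x|\ge b\}$ has a
coloring of type $(a,b)$ with finitely many colors.
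\end{lem}

\begin{proof}
The space $G\cup\partial\X$ is compact and metrizable. It has
dimension $n$ by the countable sum theorem. Fix a metric $\varrho$ on
it. By Lemma \ref{cusp}(b), $\beta(x_i,y_i)\to\infty$ if and only if
$|x_i|\to\infty$ and $\varrho(x_i,y_i)\to0$. Choose a finite open
cover of order at most $n+1$, so fine that $\beta(x,y)\ge a$ whenever
$x,y\in G$ lie in one member and $|x|$ is large. Let $\eta>0$ be such
that every $\eta$-ball lies in a member, and color $x$ by a member
containing the $\eta$-ball about $x$. A set of $\varrho$-diameter less
than $\eta$ receives at most $n+1$ colors, since the corresponding
members have a common point. For large $b$ this applies to all
$b$-narrow sets.
\end{proof}

Using translations we obtain colorings at all levels, with $b-a$
bounded.

\begin{lem}\label{level}
There are $T\ge\nu$ and $N$ such that, for every $t\ge0$, the set
$S=\{x\in G:|x|\ge t+T\}$ has a coloring of type $(t-T,t+T)$.
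Moreover, the colors can be given indices in $\{1,\dots,N\}$ so that
$\beta(x,y)<t+T$ whenever $x$ and $y$ have distinct colors of the same
index.
\end{lem}

\begin{proof}
Partition $G$ into finitely many sets $G_1,\dots,G_M$, in each of
which distinct points are more than $9\nu$ apart. Let $b_0=(2M+5)\nu$.
For $j=1,\dots,M$, let $b$ and the coloring $e_j$ be given by Lemma
\ref{top} for $a=b_{j-1}+7\nu$, and put $b_j=b+3\nu$. Let $T=b_M$.

Let $S_0$ consist of those $x\in S$ for which no $g\in I(1,x)$
satisfies $t\le|g|\le t+3\nu$. By Lemma \ref{known}(a), for $x,y\in
S_0$ we have $\beta(x,y)\notin[t+\nu,t+2\nu]$. Therefore
$\beta(x,y)>t+2\nu$ is an equivalence relation on $S_0$. Its classes
form a coloring of type $(t,t+b_0)$. We give all these colors one
index.

For $x\in S\setminus S_0$ choose $g(x)\in I(1,x)$ with
$t\le|g(x)|\le t+3\nu$, and let $S_j$ be the set of such $x$ with
$g(x)\in G_j$. Lemma \ref{beta}(d) shows that
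\begin{equation}\label{sameg}
g(x)=g(y)\quad\text{if } x,y\in S_j \text{ and }\beta(x,y)>t+4\nu.
\end{equation}
Give $x\in S_j$ the color $(j,\,g(x),\,e_j(g(x)^{-1}x))$, whose index
is determined by the first and last entries. The number of indices is
bounded independently of $t$. By Lemma \ref{beta}(c) the classes in
$S_j$ are $(t+b_{j-1}+3\nu)$-narrow. If $B\subseteq S_j$ is
$(t+b_j)$-narrow, then $g(x)$ has a constant value $g$ on $B$, and
$g^{-1}B$ is $(b_j-3\nu)$-narrow. So $B$ receives at most $n+1$
colors.

We merge these colorings one at a time, as in the finite union theorem
\cite{BD1}. Suppose that $S'=S_0\cup\dots\cup S_{j-1}$ has a coloring
of type $(t-2(j-1)\nu,\,t+b_{j-1})$. Consider each class $W$ of $S_j$
for which there are $w\in W$ and $s\in S'$ with $\beta(w,s)\ge t+b_j$.
Fix such an $s$, put $s(x)=s$ for all $x\in W$, and give $W$ the color
of $s$. For $x\in S'$ put $s(x)=x$. In both cases
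$$\beta(x,s(x))\ge t+b_{j-1}+2\nu.$$
Hence the new classes are $(t-2j\nu)$-narrow. Let $B\subseteq S'\cup
S_j$ be $(t+b_j)$-narrow. If $B\subseteq S_j$, the number of its
colors has not increased. Otherwise $s(x)$ is defined for all $x\in
B$, and $s(B)$ is a $(t+b_{j-1})$-narrow subset of $S'$. Thus the new
coloring has type $(t-2j\nu,t+b_j)$. After $M$ steps we have a
coloring of $S$ of type $(t-T,t+T)$.

Every $x\in S$ is joined to a point $x'$ that had the final color of
$x$ from the start by a chain of at most $M$ links, with $\beta\ge
t+b_0$ on each link. If $\beta(x,y)\ge t+T$, then $\beta(x',y')\ge
t+b_0-2M\nu=t+5\nu$. If the colors of $x'$ and $y'$ have the same
index, they are therefore equal, by (\ref{sameg}) or by the definition
of the coloring of $S_0$.
\end{proof}

Passing from one level to the next costs one more color.

\begin{prop}\label{radial}
There is $C$ such that, for every $r\ge1$, the group $G$ has an
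$(r,n+1)$-coloring in which $\beta(x,y)\ge|x|-Cr$ for all $x,y$ of the
same color.
\end{prop}

\begin{proof}
We may assume $r\ge T$. Let $R=(2N+10)r$ and
$A_k=\{x:kR\le|x|<(k+1)R\}$. Let $c_0$ be the constant coloring of
$G$. For $k\ge1$, Lemma \ref{level} with $t+T=kR-3r$ gives a coloring
$c_k$ of $\{x:|x|\ge kR-3r\}$ of type $(kR-5r,\,kR-3r)$. For each
class $V$ of $c_k$, of index $i$, choose $x_V\in V$ and put
$\theta(V)=kR+2ri$. Define $c(x)=(0,c_0(x))$ on $A_0$. For $k\ge 1$
and $x\in A_k\cap V$, define
$$
c(x)=\begin{cases}(k,c_k(x))&\text{if }|x|\ge\theta(V),\\
(k-1,c_{k-1}(x_V))&\text{if }|x|<\theta(V).\end{cases}
$$

Let $B$ have diameter at most $r$. If $B\subseteq A_k$ with $k\ge1$,
then $B$ is $(kR-3r)$-narrow by Lemma \ref{beta}(b). So it meets at
most $n+1$ classes $V$ of $c_k$, and their indices are distinct. The
numbers $\theta(V)$ differ by at least $2r$, so $c$ takes two values
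on at most one of the sets $B\cap V$. This gives at most $n+2$ colors.

Suppose that $B$ meets both $A_{k-1}$ and $A_k$. Then all its colors
have first entry $k-1$. Their second entries are the values of
$c_{k-1}$ on $B\cap A_{k-1}$ and at the points $x_V$, where $V$ is a
class of $c_k$ meeting $B\cap A_k$. All these points form a
$(kR-7r)$-narrow set, so there are at most $n+1$ colors.

Finally, let $x$ and $y$ have the same color, with first entry $k$.
Then $|x|<(k+2)R$ and $\beta(x,y)\ge kR-7r$. Hence
$\beta(x,y)\ge|x|-3R$.
\end{proof}

\section{Proof of the main theorem}

\begin{prop}\label{upper}
We have $\ad G\le\max\{d,n+1\}$ and $\an G\le\max\{d_{AN},n+1\}$.
\end{prop}

\begin{proof}
We may assume $n<\infty$. Fix $r\ge1$ and take the coloring from
Proposition \ref{radial}. There is $R=O(r)$, with
$R\ge\max\{r,\kappa\}$, such that
\begin{equation}\label{close}
\beta(x,y)\ge|x|-R\quad\text{and}\quad\bigl||x|-|y|\bigr|\le R
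\end{equation}
whenever $x$ and $y$ have the same color or $\dist(x,y)\le r$. For
each class $W$, let $t_W$ be the length of some element of $W$, and
let $J_W=[t_W-20R,\,t_W-3R]$. We call $W$ {\it long} if $t_W\ge20R$
and there are no $x\in W$ and $g\in I(1,x)$ with $|g|\in J_W$.
Otherwise $W$ is {\it short}.

A short class has diameter at most $44R$. This is clear if $t_W<20R$.
Otherwise take $x$ and $g$ as above. For every $y\in W$ we have
$\beta(x,y)\ge t_W-2R>|g|+\nu$, so Lemma \ref{beta}(d) with $g'=y$
gives $\dist(g,y)\le22R$.

If $W$ is long, each $x\in W$ jumps over $J_W$ in some coset $P$. If
$v$ is the end of the corresponding edge, then
$\dist(x,P)\le|x|-|v|+2\nu\le5R$.

Call two classes {\it adjacent} if their distance is at most $r$; a
class is adjacent to itself. Let $W_1$ and $W_2$ be long classes
adjacent to a class $W$, and let $x_i\in W_i$. By (\ref{close}) we
have $|t_{W_i}-t_W|\le3R$, and $x_1$ is joined to $x_2$ by a chain of
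five links with $\beta\ge t_W-3R$ on each. So $\beta(x_1,x_2)\ge
t_W-4R$. Both $J_{W_1}$ and $J_{W_2}$ contain $[t_W-17R,\,t_W-6R]$. By
Lemma \ref{jump}, $x_1$ and $x_2$ jump in the same coset. Thus every
class $W$ adjacent to some long class determines a coset $P(W)$, and
$P(W')=P(W)$ if $W$ is long and $W'$ is adjacent to $W$.

Whenever $P(W)$ is defined, choose for each $x\in W$ a point
$\pi(x)\in P(W)$ with $\dist(x,\pi(x))\le50R$. If $W$ is short, we can
and do take $\pi$ constant on $W$. Let $c_P$ be $(101R,d)$-colorings
of the peripheral cosets, with classes of diameter at most $D$. Give
each $x$ as above the new color $(P(W),c_{P(W)}(\pi(x)))$, and leave
the other points as they are. The new classes have diameter at most
$D+100R$.

Let $B$ have diameter at most $r$. If $B$ meets only short classes,
recoloring does not increase the number of its colors, which is at
most $n+2$. If $B$ meets a long class $W$, then $\pi$ is defined on
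$B$, and $\pi(B)$ is a subset of $P(W)$ of diameter at most $101R$. So
$B$ receives at most $d+1$ colors. This proves the first inequality.
If $d$ is replaced by $d_{AN}$, we can take $D=O(R)$ because
peripheral subgroups are undistorted. This proves the second.
\end{proof}

\begin{prop}\label{lower}
We have $n+1\le m$, where $m=\max\{\ad G,d+1\}$.
\end{prop}

\begin{proof}
The number $m$ is finite by \cite{Osin}. For each $\xi\in\partial\X$
choose a geodesic ray $\gamma_\xi$ from $1$ to $\xi$. By
hyperbolicity, there is an integer $D\ge1$ such that every point of
$\partial\X\times[0,\infty)$ has a neighborhood whose image under
$(\xi,t)\mapsto\gamma_\xi(\lfloor t\rfloor)$ has diameter at most $D$
in $\X$. We first construct a $(D,m)$-coloring of the vertices of $\X$
in which each class either has uniformly bounded diameter or is a
finite subset of one horoball.

Let $E=2D(d+3)$. Partition each peripheral coset $P$ into uniformly
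bounded sets $V$, with indices $i(V)\in\{1,\dots,d+1\}$, so that
distinct sets of the same index are more than $2^{E+D}D$ apart in
$\dist_P$. Choose $p_V\in V$, and let $\theta(V)=2D(i(V)+1)$, so that
$4D\le\theta(V)\le E-2D$. Let $R$ be large, and let $c$ be an
$(R,m)$-coloring of $G$ with uniformly bounded classes. We extend $c$
to $\X$ by giving $(p,k)$, for $p\in V\subseteq P$, the color
$$
\begin{cases}
c(p_V)&\text{if }1\le k<\theta(V),\\
(P,\lfloor|p_V|_\X/R\rfloor)&\text{if }\theta(V)\le k<E,\\
(P,\lfloor|(p,k)|_\X/R\rfloor)&\text{if }k\ge E.
\end{cases}
$$
The classes have the required form. Let $B$ have diameter at most $D$
in $\X$. If $B$ contains a vertex of depth at most $D$, its colors are
values of $c$ on a subset of $G$ whose diameter is bounded
independently of $R$. For large $R$ there are at most $m+1$ of them.
Otherwise $B$ lies in one horoball. If all its depths are less than
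$E$, it lies over at most $d+1$ sets $V$, of distinct indices, and has
two colors over at most one of them. This gives at most $d+2$ colors.
If some depth is at least $E$, then all depths exceed all $\theta(V)$.
The numbers being divided by $R$ then differ by a bounded amount, and
for large $R$ there are at most two colors.

Take large integers $q$ and $t_0$. Since the classes are finite, there
are integers $t_0<t_1<\dots<t_q$ such that no class contains vertices
$x,y$ with $|x|_\X\le t_i$ and $|y|_\X\ge t_{i+1}$. Let
$\tau\colon[0,1]\to[t_0,t_q]$ be an increasing homeomorphism with
$\tau(i/q)=t_i$. Give $(\xi,s)\in\partial\X\times[0,1]$ the color of
$\gamma_\xi(\lfloor\tau(s)\rfloor)$. There are finitely many colors,
and every point has a neighborhood with at most $m+1$ of them. So the
closures of the classes form a finite closed cover of order at most
$m+1$.

The projection of each class to $[0,1]$ has diameter at most $2/q$.
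By Lemma \ref{cusp}(a), the Gromov product of two vertices of the same
color at distance at least $t_0$ from $1$ tends to infinity with
$t_0$, uniformly. Hence the projections to $\partial\X$ are uniformly
small for large $t_0$. It follows that $\dim(\partial\X\times[0,1])\le
m$. Finally, $\dim(Z\times[0,1])=\dim Z+1$ for every nonempty compact
metric space $Z$ \cite{Mor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Propositions \ref{upper} and \ref{lower} give (\ref{ineq}). If $n>d$,
it yields $\ad G=n+1$. If $n\le d$, we combine it with $\ad G\ge d$.
The upper bound for $\an G$ is attained when $n<d_{AN}$ because $\an
G\ge d_{AN}$, and when $n>d$ and $n\ge d_{AN}$ because $\an G\ge\ad
G=n+1$. The only remaining case is $n=d=d_{AN}$.
\end{proof}

\section{Asymptotic and cohomological dimensions}

In this section $G$ is any finitely generated torsion-free group. Let
$C_*$ be the oriented chain complex of the full simplex on the set
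$G$. It is a free resolution of $\Z$ over $\Z G$. We fix a linear
order on $G$ and write simplices as increasing tuples. Integer parts
$\lfloor\cdot\rfloor$ and fractional parts $\{\cdot\}$ of cochains are
taken on such tuples. If $F$ is a projective resolution of $\Z$, there
are equivariant chain maps and a homotopy
\begin{equation}\label{htpy}
\psi\colon C_*\to F,\qquad \varphi\colon F\to C_*,\qquad
1-\varphi\psi=\partial h+h\partial.
\end{equation}
Stars denote the dual maps on real cochains.

Suppose that $F$ consists of finitely generated free modules with
fixed bases. If $f$ is a basis element, we call $gf$ a {\it cell
located at $g$}. Cochains are real functions on cells, $\|\cdot\|$ is
the supremum norm, and the support of a cochain is the set of
locations where it is nonzero. There are finitely many orbits of
cells, and of simplices of given dimension and bounded diameter.
Consequently, equivariant maps take these to chains of bounded
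$\ell^1$-norm lying within a bounded distance.

If $G$ has a finite classifying space, it has a resolution by finitely
generated free modules of any length $m\ge\max\{\cd G,1\}$, and $\cd
G$ is the largest $j$ with $H^j(G;\Z G)\ne0$ \cite[VIII.6]{Br}. For
such groups one has the well-known inequality
\begin{equation}\label{cdad}
\cd G\le\ad G.
\end{equation}
Indeed, let $\pi\colon G\to G$ send each class of an $(r,\ad
G)$-coloring with uniformly bounded classes to one of its points. For
large $r$ the map $\varphi^*\pi^*\psi^*$ vanishes in degrees above
$\ad G$, and it is homotopic to the identity on finitely supported
cochains.

\begin{defn}
A resolution $F$ of length $m$ by finitely generated free modules has
the {\it rounding property} if for every $\e>0$ there is $R$ such that
the following holds. For each real $m$-cochain $a$ there are an
integral $m$-cochain $z$ and a real $(m-1)$-cochain $u$, both
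supported in the $R$-neighborhood of the support of $a$, with
$\|a-z-\delta u\|\le\e$.
\end{defn}

\begin{prop}\label{crit}
Let $m\ge1$ and $\ad G\le m+1$. Suppose that either $\cd G<m$, or $G$
has a resolution $F$ of length $m$ with the rounding property. Then
$\ad G\le m$.
\end{prop}

\begin{proof}
Put $k=m+1$. If $\cd G<m$, let $F$ be a projective resolution of
length $\cd G$. Then $\psi$ vanishes in degrees at least $m$; in this
case we put $R=0$ and $a=z=u=0$ below, and ignore the conditions on
cells.

\smallskip\noindent{\it Step 1: two scales.}
Fix $r$, and let $\eta>0$ be a constant depending only on $k$, which
is specified in Step 4. Lemma \ref{pu} gives a map $p\colon G\to J$
with $\|p(x)-p(y)\|_1\le\eta$ whenever $\dist(x,y)\le r$. Here $J$ is
the simplicial complex spanned by the supports of the measures $p(x)$.
It has dimension at most $k$, its vertices lie in $G$, and the support
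of $p(x)$ is at bounded distance from $x$.

Choose $s\ge1$ as follows. For each simplex $\tau$ of $J$, the
vertices of $\tau$, the vertices occurring in $h\tau$ and the
locations occurring in $\psi\tau$ form a set of diameter at most $s$.
The chains $h\tau$ and $\psi\tau$ have $\ell^1$-norm at most $s$. The
image of a cell under $\varphi$ lies within $s$ of its location.
Simplices of diameter at most $s$ will be called {\it small}. Let $R$
be given by the rounding property for $\e=1/s$.

In the same way as $p$, choose $f\colon G\to K$, with $\dim K\le k$
and with Lipschitz constant $\epsilon$ so small that
$\epsilon(R+4s)\le1/(4k+4)$. One more condition on $\epsilon$ appears
in Step 2. Let $q(x)$ be a vertex at which $f(x)$ has its largest
coordinate. If $\dist(x,y)\le s$, then $f(x)$ has a positive
coordinate at $q(y)$. So $q$ maps small simplices to simplices of $K$.

For an oriented $k$-simplex $\sigma$ of $K$, let $O_\sigma$ be the set
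of $x$ such that all coordinates of $f(x)$ at the vertices of $\sigma$
are at least $1/(2k+2)$. Let $U_\sigma$ be the $(R+4s)$-neighborhood
of $O_\sigma$. Then $f$ maps $U_\sigma$ into the interior of $\sigma$.
In particular, the sets $U_\sigma$ are pairwise disjoint.

\smallskip\noindent{\it Step 2: smoothing the obstruction.}
Let $\omega$ be a nonnegative smooth $k$-form on $\sigma$ with
integral $1$, supported where all coordinates exceed $3/(4k+4)$. We
use the same form for all $\sigma$. For $y_0,\dots,y_k\in\sigma$, let
$w(y_0,\dots,y_k)\in[-1,1]$ be the integral of $\omega$ over the
affine simplex with these vertices. By Stokes' theorem $w$ is a
cocycle. On small simplices contained in $O_\sigma$ define
\begin{align*}
c(x_0,\dots,x_k)&=w(qx_0,\dots,qx_k),\\
c'(x_0,\dots,x_k)&=w(fx_0,\dots,fx_k),\\
\zeta(x_0,\dots,x_m)&=\sum_{i=0}^m(-1)^i
w(fx_0,\dots,fx_i,qx_i,\dots,qx_m),
\end{align*}
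and extend these cochains by zero.

The formulas remain valid on all small simplices in $U_\sigma$.
Indeed, if such a simplex has a vertex outside $O_\sigma$, then some
coordinate is less than $3/(4k+4)$ at all the points $fx_i$. It is
zero at all the points $qx_i$, so the integrals vanish. Therefore, on
all small simplices,
$$
\delta c=0,\qquad c-c'=\delta\zeta,
$$
the second identity being the prism formula. Also $\|\zeta\|\le k$,
and $\|c'\|\le1/s$ if $\epsilon$ is small enough. A small $k$-simplex
that $q$ maps onto $\sigma$ lies in $O_\sigma$. Hence, on small
simplices, $c$ is the pullback under $q$ of the indicator cochain of
$\sigma$.

\smallskip\noindent{\it Step 3: a bounded integral primitive.}
Apply the rounding property to $a=\varphi^*\zeta$, obtaining $z$ and
$u$. Define an integral $m$-cochain on $J$ by
$$
b_\sigma=h^*c+\psi^*z+\delta\lfloor h^*\zeta+\psi^*u\rfloor.
$$
Since $F_k=0$, we have $\delta z=0$, and (\ref{htpy}) gives $\delta
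h^*c=c$ on $J$. Thus $\delta b_\sigma=c$. By (\ref{htpy}) we also have
$h^*(c-c')+\delta h^*\zeta=\zeta-\psi^*a$ on $J$. So
$$
b_\sigma=h^*c'+\zeta-\psi^*(a-z-\delta u)-\delta\{h^*\zeta+\psi^*u\}.
$$
The four terms are bounded by $1$, $k$, $1$ and $k$. Hence
$\|b_\sigma\|\le2k+2$, regardless of $r$. By the definition of
$b_\sigma$, if $b_\sigma(\tau)\ne0$ then $\tau$ lies within $R+3s$ of
$O_\sigma$. All simplices of $J$ containing $\tau$ then lie in
$U_\sigma$.

\smallskip\noindent{\it Step 4: lowering the dimension.}
We modify the simplicial map $q\colon J\to K$ to a map $g\colon J\to
K^{(m)}$, as in \cite[Section 3]{Dr}. On the $(m-1)$-skeleton let
$g=q$. If $\tau$ is an $m$-simplex and $b_\sigma(\tau)\ne0$, then
$\sigma$ is unique and $q(\tau)\subseteq\partial\sigma$. We change $q$
in the interior of $\tau$ by adding a sphere of degree
$-b_\sigma(\tau)$ in $\partial\sigma\cong S^m$. On other $m$-simplices
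let $g=q$. If a $k$-simplex $\Delta$ has its vertices in $U_\sigma$,
then $g\colon\partial\Delta\to\partial\sigma$ has degree
$c(\Delta)-\delta b_\sigma(\Delta)=0$. So it extends to a map
$\Delta\to\partial\sigma$. On the remaining $k$-simplices no face has
been changed and $q$ maps into $K^{(m)}$, so we keep $g=q$.

We make each choice depend only on the map $q$ between the ordered
vertex sets and on the values of $b_\sigma$. For a given $k$ there are
finitely many such data. So there is $\eta=\eta(k)>0$ such that points
of one simplex of $J$ at $\ell^1$-distance at most $\eta$ have images
at distance less than $1/(2k)$. We take $\eta<1$.

Let $\dist(x,y)\le r$. The normalized pointwise minimum of $p(x)$ and
$p(y)$ lies in the carriers of both, within $\eta$ of each. Hence
$\|gp(x)-gp(y)\|_1<1/k$. Color $x$ by a vertex at which $gp(x)$ has
its largest coordinate; this coordinate is at least $1/k$. Then the
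colors of all $y$ as above lie in the support of $gp(x)$, so we have
an $(r,m)$-coloring. The color of $x$ lies in the support of $f(v)$
for some $v$ in the support of $p(x)$. Thus it is at bounded distance
from $x$, and the classes are uniformly bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We may assume $\cd G<\infty$, so that $G$ is torsion-free. If $\ad
G\ge\cd G+2$, Proposition \ref{crit} with $m=\ad G-1$ gives a
contradiction.

Now let $G$ be the fundamental group of a closed aspherical manifold
of dimension $m\ge1$, and let $F$ be a resolution of length $m$ by
finitely generated free modules. By (\ref{cdad}) and Proposition
\ref{crit}, it suffices to check the rounding property. Let the
finitely supported integral cochain $\alpha$ represent a generator of
$H^m(G;\Z G)\cong\Z$. For all $g,g'\in G$, the cochain $g\alpha$ is
cohomologous to $\pm g'\alpha$, and the indicator of any $m$-cell is
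cohomologous to a multiple of $g\alpha$. By equivariance, the
primitives can be taken within a bounded distance of $g$ when $g'$ or
the cell is within a bounded distance of $g$.

Fix $\rho$, and choose a maximal family of disjoint $\rho$-balls
$B_y$, with centers $y\in Y$. Up to a coboundary, any $m$-cochain $a$
equals $\sum_{y\in Y}t_y\,y\alpha$ with real $t_y$. Put
$z=\sum\lfloor t_y\rfloor y\alpha$, and replace each $\{t_y\}y\alpha$
by the average of the cohomologous cochains $\pm\{t_y\}g\alpha$, $g\in
B_y$. We obtain $\|a-z-\delta u\|\le\|\alpha\|_1/\#B_y$, where $z$ and
$u$ are supported within a distance of the support of $a$ that depends
only on $\rho$. The bound tends to $0$ as $\rho\to\infty$.
\end{proof}

\section{The borderline case}\label{border}

We return to relatively hyperbolic groups. Under the assumptions of
Theorem \ref{coh}, $G$ has a finite classifying space \cite{Dah}. Put
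$m=\cd G$ and suppose that $m\ge2$. Let $F$ and $F^\lambda$ be
resolutions of length $m$ by finitely generated free modules for $G$
and $H_\lambda$. The complex
$$
F'=\bigoplus_\lambda\Z G\otimes_{\Z H_\lambda}F^\lambda
$$
is a direct sum of copies of the $F^\lambda$, one for each peripheral
coset. The inclusions $H_\lambda\le G$ induce an equivariant chain map
$\iota\colon F'\to F$. On the cohomology of bounded cochains,
$\iota^*$ gives the restriction map
\begin{equation}\label{res}
H^m(G;\ell^\infty(G))\longrightarrow\bigoplus_\lambda
H^m(H_\lambda;\ell^\infty(G)).
\end{equation}
Milizia \cite[Theorem 1.3]{Mil}, extending work of Gersten and
Mineyev, proved that $H^j(G,\Hl;\ell^\infty(G))=0$ for all $j\ge2$
whenever $G$ is finitely generated and hyperbolic relative to $\Hl$.
Hence (\ref{res}) is bijective.

\begin{lem}\label{om}
There is $C_0$ such that, for every bounded $m$-cochain $a$ on $F$ and
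every bounded $(m-1)$-cochain $v$ on $F'$, there is $u$ with
$$
\|u\|\le C_0(\|a\|+\|v\|),\qquad
\|a-\delta u\|\le C_0\|\iota^*a-\delta v\|.
$$
\end{lem}

\begin{proof}
All $m$-cochains are cocycles. As (\ref{res}) is surjective, the open
mapping theorem gives $\iota^*a-\delta v=\iota^*a'-\delta v'$ with
$\|a'\|+\|v'\|\le C\|\iota^*a-\delta v\|$. The pair $(a-a',v-v')$ lies
in the Banach space $Z$ of bounded pairs $(a_0,v_0)$ with
$\iota^*a_0=\delta v_0$. As (\ref{res}) is injective, the Banach space
of bounded triples $(a_0,v_0,u)$ with $(a_0,v_0)\in Z$ and $a_0=\delta
u$ projects onto $Z$. Applying the open mapping theorem again, we get
$a-a'=\delta u$ with the required bound on $\|u\|$.
\end{proof}

\begin{prop}\label{round}
If $d\le m$ and $H_m(H_\lambda;\ell^1(H_\lambda))=0$ for all
$\lambda$, then $F$ has the rounding property.
\end{prop}

\begin{proof}
Fix $\e>0$ and an $m$-cochain $a$. Subtracting its integer part, we
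may assume $\|a\|\le1$. Let $D$ be such that $\partial$, $\varphi$ and
$\iota$ take each cell to a chain lying within $D$ of its location.
Let $\rho\ge D$ be large. In this proof {\it bounded} means bounded
independently of $a$, while the constants in $O(1/\rho)$ are
independent of both $a$ and $\rho$.

Take the sets $P^\circ$ from Lemma \ref{far} with $R=4\rho+4D$. Their
$2D$-neighborhoods are pairwise more than $4\rho$ apart. Since $d\le
m$, the union $\Omega$ of these neighborhoods has a
$(4\rho,m)$-coloring with uniformly bounded classes. Define $\mu$ on
$\Omega$ by Lemma \ref{pu} with $r=\rho$, and let $\mu(x)$ be the
point mass at $x$ for $x\notin\Omega$. Let $\pi(x)$ be a point in the
support of $\mu(x)$.

Identifying $C_j\otimes\mathbb R$ with the $(j+1)$st exterior power of
$\mathbb RG$, we extend $\mu$ and $\pi$ to chain maps, for example
$\mu[x_0,\dots,x_j]=\mu(x_0)\wedge\dots\wedge\mu(x_j)$. The prism
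operator
$$
\Pi[x_0,\dots,x_j]=\sum_{i=0}^j(-1)^i\mu(x_0)\wedge\dots\wedge\mu(x_i)
\wedge\pi(x_i)\wedge\dots\wedge\pi(x_j)
$$
satisfies $\partial\Pi+\Pi\partial=\pi-\mu$. Put $\bar a=\psi^*a$,
$e=\{\bar a\}$ and $z=\varphi^*\pi^*\lfloor\bar a\rfloor$. Then $z$ is
integral and is supported within a bounded distance of the support of
$a$. We have
$$
a-z=(a-\varphi^*\psi^*a)+\varphi^*(\bar a-\pi^*\bar a)
+\varphi^*\pi^*e.
$$
The first two terms are coboundaries of bounded cochains. For the
first this is because $\psi\varphi$ is equivariantly homotopic to the
identity. For the second it is because $\bar a$ is a cocycle and $\pi$
moves points a bounded distance. Applying $\Pi$ to the third term, we
get
$$
a-z=\delta u_1+a_1,\qquad a_1=\varphi^*(\mu^*e+\Pi^*\delta e),
$$
with $u_1$ and $a_1$ bounded.

Let $\tau=[x_0,\dots,x_m]$ be a simplex in $\Omega$ of diameter at
most $2D$. The supports of the measures $\mu(x_i)$ together contain at
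most $m+1$ points, so $\Pi\tau=0$. Also
$\|\mu\tau\|_1\le\|\mu(x_1)-\mu(x_0)\|_1=O(1/\rho)$. Thus
$a_1=O(1/\rho)$ on cells within $D$ of some $P^\circ$. It follows
that, on the summand of $F'$ corresponding to $P$, we have
$\iota^*a_1=O(1/\rho)$ on all cells located in $P^\circ$.

The other $m$-cells of this summand are translates by $e_P$ of cells
from a fixed finite set in $F^\lambda$. By assumption $F^\lambda$ has
no nonzero summable $m$-cycles. By the Hahn--Banach theorem,
coboundaries of finitely supported cochains are therefore dense among
the $m$-cochains vanishing at infinity. Approximating the indicators
of the cells in our finite set in this way, we find a bounded cochain
$v$ on $F'$ with $\|\iota^*a_1-\delta v\|=O(1/\rho)$. We now fix
$\rho$ large enough. Lemma \ref{om} then gives a bounded $u_2$ such
that $u'=u_1+u_2$ satisfies
$$
\|a-z-\delta u'\|\le\e/2.
$$

It remains to localize $u'$. Let $A$ be the union of the supports of
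$a$ and $z$. Put $\chi(g)=\max\{0,1-\dist(g,A)/T\}$ and $u=\chi u'$.
On a cell located at $g$, the value of $a-z-\delta u$ differs from
that of $\chi(g)(a-z-\delta u')$ by at most a constant times
$\|u'\|/T$. For large $T$, independent of $a$, we obtain $\|a-z-\delta
u\|\le\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coh}]
Let $m=\cd G$. By (\ref{cdad}) we have $\ad G\ge\max\{m,d\}$. If
$m\le1$, then $G$ is free by Stallings' theorem, and the formula is
clear. So let $m\ge2$. Since $\ad G$ is finite \cite{Osin}, Theorem
\ref{gap} gives $\ad G\le m+1$. This completes the proof if $d>m$. If
$d=m$, then Theorem \ref{main} excludes $n>d$, and gives $\ad G=d$
when $n<d$.

There remain the cases $d<m$ and $n=d=m$. In the first,
$H_m(H_\lambda;\ell^1(H_\lambda))=0$ because $\cd H_\lambda\le d$ by
(\ref{cdad}). In the second, this vanishing holds unless we are in the
exceptional case. Propositions \ref{round} and \ref{crit} now give
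$\ad G\le m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{gap}, $\ad H_\lambda=\cd H_\lambda\le\cd G$. If $\cd
H_\lambda<d$, then $H_d(H_\lambda;\ell^1(H_\lambda))=0$. If $\cd
H_\lambda=d$, Poincar\'e duality identifies this group with a space of
summable functions on $H_\lambda$ that are invariant up to sign. It is
again zero, as $H_\lambda$ is infinite. So Theorem \ref{coh} applies.

The group $\pi_1(M)$ is hyperbolic relative to its cusp subgroups
\cite{Bow,F}. These are virtually nilpotent, hence of finite
asymptotic dimension, and are fundamental groups of closed aspherical
manifolds of dimension $\dim M-1$. As $M$ is aspherical and
noncompact, $\cd\pi_1(M)=\dim M-1$.
\end{proof}

Finally, we show that both values allowed by Theorem \ref{main} for
$n=d\ge1$ are attained. If $G$ is the fundamental group of a
noncompact hyperbolic $(d+1)$-manifold of finite volume, with its cusp
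subgroups, then $\partial\X=S^d$ and $\ad G=d$ by Corollary \ref{cor}.
Now let $G$ be the fundamental group of a closed hyperbolic
$(d+1)$-manifold that contains a closed embedded totally geodesic
hypersurface. The fundamental group of the hypersurface is quasiconvex
and malnormal, so $G$ is hyperbolic relative to it \cite{Bow}. This
subgroup has asymptotic dimension $d$, while $\ad G=d+1$. The
inequalities (\ref{ineq}) then force $n=d$.

\end{document}
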